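\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epf}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\wt}{\mathrm{wt}\,}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\red}{\mathrm{red}}

\title{\bf Partition functions, degenerations and the reconstruction
problem for self-dual vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

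\begin{abstract}
We determine exactly how much of a simple self-dual M\"obius vertex
algebra $V$ of CFT type can be recovered from its partition functions in
all genera. No rationality, cofiniteness, finite generation or unitarity
is assumed. We construct a canonical degeneration $V^{\red}$ of $V$ and
prove that $V$ and $W$ have the same partition functions if and only if
$V^{\red}$ and $W^{\red}$ are isomorphic. We show that $V\cong V^{\red}$
if and only if the invariant form is nondegenerate on the partition
subalgebra of $V$, and we also characterize this property in terms of
automorphisms. If $V^{\red}$ has a finite automorphism group, then $V$ is
the only algebra with its partition functions. On the other hand, for
every central charge, we give families of vertex operator algebras with
no weight one elements, depending on arbitrarily many moduli, that have
one and the same canonical degeneration.
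\end{abstract}

\section{Introduction}

Friedan and Shenker proposed in \cite{FS} that a two-dimensional conformal
field theory should be recoverable from its vacuum amplitudes on Riemann
surfaces of all genera. For a vertex operator algebra $V$ of CFT type with
a nondegenerate invariant bilinear form, these amplitudes always make
sense as formal series. One attaches $g$ handles to the sphere and sums
over an orthonormal basis of $V$ along each handle. The reconstruction
problem asks what these series, the partition functions of $V$, say about
$V$.

Gaberdiel and Volpato showed in \cite{GV} that the vacuum amplitudes of a
meromorphic theory determine its affine symmetry. Codogni \cite{C} and
Carpi and Codogni \cite{CC} developed the mathematical theory of partition
functions and related them to Teichm\"uller modular forms. They studied
the reconstruction problem, mainly for holomorphic and for unitary
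algebras, by means of the partition subalgebra $P(V)$, which is spanned by
the states that the handles create from the vacuum. This subalgebra is
fixed by every automorphism and is usually much smaller than $V$. So one
difficulty is to pass from $P(V)$ to $V$. A second difficulty appears when
there is no positivity: the invariant form can be degenerate on $P(V)$,
and the partition functions cannot see its radical.

In the present paper, we solve the reconstruction problem for all simple
self-dual M\"obius vertex algebras of CFT type, in the following sense.
Call $V$ reduced if the invariant form is nondegenerate on $P(V)$. We
prove that among the algebras with the partition functions of $V$ there is
exactly one reduced algebra $V^{\red}$, up to isomorphism, and that it is
a degeneration of all the others. Thus the partition functions carry the
same information as the isomorphism class of $V^{\red}$. In particular, a
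reduced algebra is recovered in its entirety, and not only its partition
subalgebra. It is necessary to work with M\"obius vertex algebras, since
$V^{\red}$ need not have a conformal vector when $V$ has one.

We then study when $V$ and $V^{\red}$ coincide. We prove that $V$ is
reduced if and only if its automorphism group acts on the weight spaces
through reductive groups and has $P(V)$ as its fixed-point subalgebra. We
prove that $V$ is reduced if it has a real form which is definite on a
generating set of weight spaces; nothing is required of the higher weight
spaces. We also prove that reconstruction can fail only when $V^{\red}$
has continuous symmetries. It does fail: the reduced algebra generated by
$2s+2$ generalized free fields of weight $2$ is the canonical degeneration
of vertex operator algebras of every central charge, whose isomorphism
classes remember a cubic form in $s$ variables. These examples are not
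$C_{2}$-cofinite. We do not decide here whether every $C_{2}$-cofinite
self-dual algebra is reduced.

Our method is invariant theory. The principle that the scalar invariants
of an algebraic structure determine a closed orbit is classical for
representations (see \cite{P}), and it was used for general tensors by
Schrijver \cite{S} and for Hopf algebras by Meir \cite{M}. The passage
from $V$ to $V^{\red}$ is analogous to the semisimplification of Andr\'e
and Kahn \cite{AK}. A vertex algebra has infinitely many structure
constants, and the closed orbits attached to its truncations need not
project onto one another. We show that their projections stabilize and
that the limit is characterized by a condition on $P(V)$ alone.

The paper is organized as follows. In Section 2, we review self-dual
algebras and their partition functions. In Section 3, we show that the
partition functions give all invariants of the structure constants. In
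Section 4, we introduce reduced algebras. The main theorem is proved in
Section 5. In Section 6, we discuss automorphisms and give two criteria
for reconstruction. The examples are constructed in Section 7.

\section{Review of self-dual algebras and their partition functions}

In this section, we fix the terminology and record some standard
consequences of the axioms. Our reference is \cite{FHL}. We write
$Y(v,x)=\sum_{m\in\Z}v_{m}x^{-m-1}$, and $\N$ contains $0$.

A {\it M\"obius vertex algebra of CFT type} is a graded vertex algebra
$V=\coprod_{n\in\N}V_{(n)}$ over $\C$, with $\dim V_{(n)}<\infty$ and
$V_{(0)}=\C\one$, together with an action of $\mathfrak{sl}_{2}$ by
operators $L(-1)$, $L(0)$, $L(1)$. These operators annihilate $\one$,
$L(0)$ gives the grading, and for homogeneous $v$,
\begin{equation}\label{comm}
\begin{aligned}
{}[L(-1),v_{m}]&=(L(-1)v)_{m}=-mv_{m-1},\\
[L(1),v_{m}]&=(L(1)v)_{m}+(2\,\wt v-m-2)v_{m+1}.
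\end{aligned}
\end{equation}
Isomorphisms are required to commute with the operators $L(j)$. Let
$\varepsilon:V\to\C$ be the projection to $V_{(0)}=\C\one$.

\begin{defn}
{\rm A {\it self-dual algebra} is a M\"obius vertex algebra $V$ of CFT
type with a nondegenerate symmetric bilinear form such that
$(\one,\one)=1$, $(L(j)u,w)=(u,L(-j)w)$ and
\begin{equation}\label{inv}
(Y(v,x)u,w)=(u,Y(e^{xL(1)}(-x^{-2})^{L(0)}v,x^{-1})w).
\end{equation}}
\end{defn}

A possibly degenerate form with these properties exists if and only if
$L(1)V_{(1)}=0$, and it is nondegenerate if and only if $V$ is simple
(see \cite{Li} and \cite{R}). Setting $u=\one$ in (\ref{inv}) and taking
the constant term, we obtain
\begin{equation}\label{form}
(v,w)=(-1)^{n}\sum_{j=0}^{n}\frac{1}{j!}\,
\varepsilon\big((L(1)^{j}v)_{2n-j-1}w\big)
\end{equation}
for $v\in V_{(n)}$. In particular, isomorphisms preserve the forms.

\begin{rema}\label{omega}
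{\rm There is at most one conformal vector giving the operators $L(j)$
for $j=-1,0,1$. Indeed, let $\omega$ and $\omega'$ be two such vectors and
let $\eta=\omega-\omega'$. Then $\eta_{1}=\eta_{2}=0$ and
$\eta_{3}\omega\in\C\one$, so skew-symmetry gives $2\eta=\omega_{1}\eta=0$.
Thus two vertex operator algebras which are isomorphic as self-dual
algebras are isomorphic as vertex operator algebras.}
\end{rema}

For $\bn=(n_{1},\dots,n_{k})\in\N^{k}$, let
$V_{\bn}=V_{(n_{1})}\otimes\cdots\otimes V_{(n_{k})}$, equipped with the
tensor product form. For $\mm\in\Z^{k}$, define
$\Phi_{\mm}:V_{\bn}\to V$ by
$$\Phi_{\mm}(v^{1}\otimes\cdots\otimes v^{k})
=v^{1}_{m_{1}}\cdots v^{k}_{m_{k}}\one.$$
Its image lies in a single weight space. The series
$\varepsilon(Y(v^{1},z_{1})\cdots Y(v^{k},z_{k})\one)$ is the expansion of
a rational function $F(v^{1},\dots,v^{k};z_{1},\dots,z_{k})$. This
function is invariant under simultaneous permutations of the $v^{i}$ and
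the $z_{i}$, and its product with
$\prod_{i<j}(z_{i}-z_{j})^{n_{i}+n_{j}}$ is a homogeneous polynomial whose
degree depends only on $\bn$.

We say that a linear combination is {\it universal} if it is finite and
its coefficients depend only on the weights, indices and other
combinatorial data involved, and not on $V$ or on the vectors.

\begin{lemma}\label{reorder}
For any permutation $\sigma$, the number
$\varepsilon(v^{1}_{m_{1}}\cdots v^{k}_{m_{k}}\one)$ is a universal linear
combination of numbers of the form
$\varepsilon(v^{\sigma(1)}_{l_{1}}\cdots v^{\sigma(k)}_{l_{k}}\one)$.
\end{lemma}
\pf
The first number is a coefficient of one expansion of $F$. It is therefore
a universal linear combination of the finitely many coefficients of the
polynomial above. The same polynomial is the product of
$\prod_{i<j}(z_{i}-z_{j})^{n_{i}+n_{j}}$ with the expansion of $F$ in the
order given by $\sigma$.
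\epf

\begin{lemma}\label{inj}
If $t\in V_{\bn}$ and $\Phi_{\mm}(t)=0$ for all $\mm$, then $t=0$.
\end{lemma}
\pf
For homogeneous $u$ and $v$, let
$\ell_{u}(v)=\varepsilon(u_{\wt u+\wt v-1}v)$. Since $V$ is of CFT type,
associativity shows that the value of
$(w-z)^{\wt u+\wt v}F(u,v,\dots;w,z,\dots)$ at $w=z$ is $\ell_{u}(v)$
times the function $F$ of the remaining arguments. By assumption,
$F(u^{1}\otimes\cdots\otimes u^{k}\otimes t)=0$ for all homogeneous
$u^{i}$. Using the preceding formula $k$ times, we obtain
$(\ell_{u^{1}}\otimes\cdots\otimes\ell_{u^{k}})(t)=0$. By (\ref{form}),
the functionals $\ell_{u}$ span the dual of each weight space. Thus $t=0$.
\epf

Let $\gamma_{n}=\sum u\otimes u$, where $u$ runs over an orthonormal basis
of $V_{(n)}$, and let $\gamma_{n}=0$ for $n<0$.

\begin{defn}
{\rm For $g\ge 1$, the {\it genus $g$ partition function} of $V$ is
$$Z^{V}_{g}=\sum_{n_{1},\dots,n_{g}\in\N}
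F(\gamma_{n_{1}}\otimes\cdots\otimes\gamma_{n_{g}};z_{1},\dots,z_{2g})\,
q_{1}^{n_{1}}\cdots q_{g}^{n_{g}}.$$
We write $Z^{V}=Z^{W}$ if $Z^{V}_{g}=Z^{W}_{g}$ for all $g$. A
{\it Casimir word} is a vector
$\Phi_{\mm}(\gamma_{n_{1}}\otimes\cdots\otimes\gamma_{n_{g}})$ with
$g\in\N$ and $\mm\in\Z^{2g}$; for $g=0$ this is $\one$. The span $P(V)$ of
the Casimir words is called the {\it partition subalgebra} of $V$.}
\end{defn}

Up to conventions for the signs of the sewing parameters $q_{i}$, the
series $Z^{V}_{g}$ is the one obtained by attaching a handle at each pair
of points $z_{2i-1}$, $z_{2i}$ (see \cite{C} and \cite{CC}). Its expansion
coefficients are the values of $\varepsilon$ on the Casimir words.

\section{Partition functions and invariants of the structure constants}

In this section, we identify the information in the partition functions
with the values of the polynomial invariants of a product of orthogonal
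groups.

\begin{lemma}\label{L1}
The vector
$$\Phi_{\mm}\big((L(1)^{j_{1}}\otimes\cdots\otimes L(1)^{j_{2g}})
(\gamma_{n_{1}}\otimes\cdots\otimes\gamma_{n_{g}})\big)$$
is a universal linear combination of Casimir words. The space $P(V)$ is
graded and stable under $L(\pm1)$.
\end{lemma}
\pf
Since $L(1)$ and $L(-1)$ are adjoint,
$(L(1)\otimes1)\gamma_{n}=(1\otimes L(-1))\gamma_{n-1}$, and the same holds
with the two factors exchanged. Hence
$$(L(1)^{i}\otimes L(1)^{j})\gamma_{n}
=(1\otimes L(1)^{j}L(-1)^{i})\gamma_{n-i}.$$
On $V_{(n-i)}$, the operator $L(1)^{j}L(-1)^{i}$ is a universal linear
combination of operators $L(-1)^{a}L(1)^{b}$, and
$$(1\otimes L(-1)^{a}L(1)^{b})\gamma_{n-i}
=(L(-1)^{b}\otimes L(-1)^{a})\gamma_{n-i-b}.$$
The powers of $L(-1)$ are removed by the first formula in (\ref{comm}).
This proves the first assertion. The second follows from it, from
(\ref{comm}) and from the homogeneity of Casimir words.
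\epf

We use the bilinear form to identify tensors with multilinear forms. For
$a,b,c\in\N$, let $\mu_{a,b,c}\in V_{(a)}\otimes V_{(b)}\otimes V_{(c)}$
be the form $\mu_{a,b,c}(u,v,w)=(u_{a+b-c-1}v,w)$. A {\it network} is a
prescription of the following kind: take a tensor product of finitely many
tensors $\mu_{a,b,c}$, $\gamma_{n}$ and $\one$, contract some pairs of
factors of equal weight, and order the remaining factors, which we call
{\it free}. A network has a value in every self-dual algebra.

\begin{prop}\label{network}
The value of a network with no free factor is a universal linear
combination of values of $\varepsilon$ on Casimir words. The value of a
network with one free factor belongs to $P(V)$.
\end{prop}
\pf
Call a multilinear form on $V_{\bn}$ {\it elementary} if it is given by
$$\varepsilon\big((L(1)^{j_{1}}v^{1})_{m_{1}}\cdots
(L(1)^{j_{k}}v^{k})_{m_{k}}\one\big)$$
for some $j_{i}\in\N$ and $m_{i}\in\Z$. By Lemma \ref{reorder}, permuting
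the arguments of an elementary form gives a universal linear combination
of elementary forms. By (\ref{form}) and $v=v_{-1}\one$, the tensors
$\one$, $\gamma_{n}$ and $\mu_{a,b,c}$ are such linear combinations.

The tensor product of two elementary forms is elementary or $0$. To see
this, let $w$ be the vector to which $\varepsilon$ is applied in the second
form. Its weight is determined by the indices. If this weight is not $0$,
the second form vanishes. If it is $0$, then $w=\varepsilon(w)\one$, and we
substitute $w$ for $\one$ in the first form.

Thus the value of a network is obtained by contracting pairs of arguments
in a universal linear combination of elementary forms. We may assume that
the two arguments in each pair are adjacent and that the free argument, if
there is one, comes first. If there is no free argument, Lemma \ref{L1}
gives the result. If there is one, of weight $n$, then Lemma \ref{L1}
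shows that we have a linear combination of functionals
$v\mapsto\varepsilon((L(1)^{j}v)_{m}w)$ on $V_{(n)}$ with $w\in P(V)$. By
(\ref{inv}),
$$\varepsilon(Y(u,x)w)
=\big(w,e^{x^{-1}L(-1)}e^{xL(1)}(-x^{-2})^{L(0)}u\big).$$
So these functionals are linear combinations of functionals
$v\mapsto(L(-1)^{a}L(1)^{b}w,v)$. By Lemma \ref{L1}, they are represented
by elements of $P(V)$.
\epf

Fix integers $d_{n}\ge0$ with $d_{0}=1$, and let $E_{n}=\C^{d_{n}}$ with
the standard bilinear form. Write $E_{0}=\C\one$, define $E_{\bn}$ in the
same way as $V_{\bn}$, and let
$$O_{N}=\prod_{n=1}^{N}O(E_{n}),\qquad
S_{N}=\bigoplus_{a,b,c\le N}E_{a}\otimes E_{b}\otimes E_{c}.$$
Let $O$ and $S$ be the inverse limits of the groups $O_{N}$ and the spaces
$S_{N}$. All projections to $S_{N}$ are denoted by $\pi_{N}$, and we write
$x_{N}=\pi_{N}(x)$.

Let $V$ be a self-dual algebra with $\dim V_{(n)}=d_{n}$. After choosing
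isometries $V_{(n)}\cong E_{n}$ preserving $\one$, the tensors
$\mu_{a,b,c}$ give a point $x\in S$, which we call a {\it point of $V$}.
It determines the vertex operators, the operator $L(-1)v=v_{-2}\one$ and
its adjoint $L(1)$. Two self-dual algebras are isomorphic if and only if
their points are in the same $O$-orbit.

Conversely, each component of each axiom, applied to homogeneous vectors,
involves only finitely many structure constants, because there are no
negative weights. So the points of self-dual algebras form an $O$-stable
subset of $S$ defined by polynomial equations, each of which is an
equation on some $S_{N}$.

A {\it covariant} is an $O_{N}$-equivariant polynomial map
$f:S_{N}\to E_{\bn}$, where all $n_{i}\le N$. We also regard $f$ as a map
on $S_{M}$ for $M\ge N$ and on $S$. Covariants with values in $\C$ are
{\it invariants}. The first fundamental theorem for orthogonal groups
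\cite{W} says that the invariant tensors in a tensor power of the standard
representation are spanned by the complete pairings. By polarization, the
covariants are exactly the linear combinations of networks.

\begin{cor}\label{invariants}
Let $V$ and $W$ be self-dual algebras. Then $Z^{V}=Z^{W}$ if and only if
$\dim V_{(n)}=\dim W_{(n)}$ for all $n$ and every invariant takes the same
value at the points of $V$ and $W$. If $x$ is a point of $V$, then
$P(V)\cap V_{(n)}$ is the set of values $f(x)$ of the covariants $f$ with
values in $E_{n}$.
\end{cor}
\pf
The number $\dim V_{(n)}$ is the contraction of $\gamma_{n}$ and hence the
value of a network. Casimir words and the values of $\varepsilon$ on them
are also values of networks. The result now follows from Proposition
\ref{network}.
\epf

In particular, $P(V)$ is closed under all products $u_{m}v$, which
justifies its name.

\section{Reduced algebras}

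In this section, we introduce the algebras that can be reconstructed, and
we show that the condition defining them controls tensors of every order.

\begin{defn}
{\rm A self-dual algebra $V$ is {\it reduced} if the restriction of its
bilinear form to $P(V)$ is nondegenerate.}
\end{defn}

\begin{defn}
{\rm Let $x$ be a point of $V$. A covariant $f$ with values in $E_{\bn}$ is
{\it negligible for $V$} if $(f(x),h(x))=0$ for every covariant $h$ with
values in $E_{\bn}$.}
\end{defn}

Since $(f,h)$ is an invariant, Corollary \ref{invariants} shows that two
algebras with the same partition functions have the same negligible
covariants.

The map $\Phi_{\mm}$ depends polynomially and equivariantly on finitely
many structure constants. So $\Phi_{\mm}$ and its transpose
$\Phi_{\mm}^{t}$ send covariants to covariants. From
$(\Phi_{\mm}f,h)=(f,\Phi_{\mm}^{t}h)$, we see that both send negligible
covariants to negligible covariants.

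\begin{prop}\label{reduced}
A self-dual algebra $V$ with point $x$ is reduced if and only if $f(x)=0$
for every covariant $f$ that is negligible for $V$.
\end{prop}
\pf
By Corollary \ref{invariants}, $V$ is reduced if and only if the condition
holds for covariants with values in a single space $E_{n}$. Assume that
$V$ is reduced and let $f$ be negligible with values in $E_{\bn}$. Each
$\Phi_{\mm}f$ is negligible and takes values in a single weight space.
Hence $\Phi_{\mm}(f(x))=0$ for all $\mm$. By Lemma \ref{inj}, $f(x)=0$.
\epf

\section{Existence and uniqueness of the reduced degeneration}

In this section, we prove the main theorem. We use the following standard
facts (see \cite{PV}). Let $G$ be a complex reductive group, not
necessarily connected, acting linearly on a finite-dimensional space $X$.

\begin{enumerate}
\item[(I1)] The closure of every orbit contains exactly one closed orbit.
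Two points give the same closed orbit if and only if every invariant
polynomial takes the same value at them.
\item[(I2)] If the orbit of $p$ is closed, then its stabilizer $G_{p}$ is
reductive. Moreover, for every finite-dimensional $G$-module $E$, the
values at $p$ of the equivariant polynomial maps $X\to E$ fill the space
$E^{G_{p}}$.
\end{enumerate}

\begin{defn}
{\rm Let $V$ and $W$ be self-dual algebras with the same graded dimension
and with points $x$ and $y$. We say that $W$ is a {\it degeneration} of
$V$ if $y_{N}\in\overline{O_{N}x_{N}}$ for all $N$.}
\end{defn}

By Corollary \ref{invariants}, a degeneration of $V$ has the same partition
functions as $V$. We first show that isomorphism can be tested on
truncations.

\begin{lemma}\label{limit}
Let $x,y\in S$, and assume that $K_{N}=\{g\in O_{N}\mid gx_{N}=y_{N}\}$ is
nonempty for all $N$. Then $K=\{g\in O\mid gx=y\}$ is nonempty. For each
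$N$, the image of $K$ in $O_{N}$ equals the image of $K_{M}$ for all
sufficiently large $M$.
\end{lemma}
\pf
The set $K_{M}$ is a coset of a closed subgroup of $O_{M}$. Its image in
$O_{N}$ is therefore nonempty and closed. These images decrease with $M$,
so they are eventually equal to a nonempty set $K'_{N}$. The projections
$K'_{N+1}\to K'_{N}$ are surjective, and $K$ is the inverse limit of the
sets $K'_{N}$.
\epf

\begin{thm}\label{main}
Let $V$ be a self-dual algebra.
\begin{enumerate}
\item There is a reduced self-dual algebra $V^{\red}$ which is a
degeneration of every self-dual algebra $W$ with $Z^{W}=Z^{V}$.
\item Every reduced self-dual algebra $W$ with $Z^{W}=Z^{V}$ is isomorphic
to $V^{\red}$.
\end{enumerate}
\end{thm}
\pf
Let $x$ be a point of $V$, and let $C_{M}$ be the closed orbit in
$\overline{O_{M}x_{M}}$. By (I1) and Corollary \ref{invariants}, $C_{M}$
depends only on the partition functions of $V$.

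We first construct $V^{\red}$. The invariants of $O_{M}$ take the same
values on the orbit $\pi_{M}(C_{M+1})$ as at $x_{M}$. By (I1),
$C_{M}\subset\overline{\pi_{M}(C_{M+1})}$. Hence for $N\le M$,
$$\pi_{N}(C_{M})\subset\overline{\pi_{N}(C_{M+1})}.$$
Both $\pi_{N}(C_{M})$ and $\pi_{N}(C_{M+1})$ are $O_{N}$-orbits. If they
are different, the second has larger dimension. So for fixed $N$, the orbit
$\pi_{N}(C_{M})$ is independent of $M$ when $M$ is large. Denote it by
$D_{N}$. Then $\pi_{N}(D_{N+1})=D_{N}$, and we can choose $y\in S$ with
$y_{N}\in D_{N}$ for all $N$.

Let $W$ be any self-dual algebra with $Z^{W}=Z^{V}$, and let $x'$ be a
point of $W$. From $C_{M}\subset\overline{O_{M}x'_{M}}$, we obtain
\begin{equation}\label{closure}
D_{N}\subset\overline{O_{N}x'_{N}}.
\end{equation}
Each axiom is a polynomial equation on some $S_{N}$ that holds on
$O_{N}x'_{N}$. So $y$ is a point of a self-dual algebra $V^{\red}$, and
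this algebra is a degeneration of $W$. In particular, it has the same
partition functions and the same negligible covariants as $V$.

Next we show that $V^{\red}$ is reduced. Let $f:S_{N}\to E_{\bn}$ be
negligible. Choose $M\ge N$ and $p\in C_{M}$ such that
$\pi_{N}(p)=y_{N}$, and let $H$ be the stabilizer of $p$ in $O_{M}$. For
every covariant $h:S_{M}\to E_{\bn}$, we have
$$(f(p),h(p))=(f(x),h(x))=0.$$
By (I2), the vector $f(p)\in E_{\bn}^{H}$ is orthogonal to $E_{\bn}^{H}$.
Since $H$ is reductive, $E_{\bn}$ is the orthogonal direct sum of
$E_{\bn}^{H}$ and the sum of the nontrivial isotypic components. So the
form is nondegenerate on $E_{\bn}^{H}$, and $f(y)=f(p)=0$. By Proposition
\ref{reduced}, $V^{\red}$ is reduced. This proves Part 1.

Now assume that $W$ is reduced. The ideal of $\overline{D_{N}}$ in
$\C[S_{N}]$ is a sum of finite-dimensional irreducible $O_{N}$-modules
$U$. Evaluation gives an equivariant polynomial map $S_{N}\to U^{*}$. The
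module $E_{1}\oplus\cdots\oplus E_{N}$ is faithful and self-dual, so
$U^{*}$ embeds in one of its tensor powers and hence in some $E_{\bn}$. We
obtain a covariant $f$ whose zeros are the common zeros of $U$. Since
$f(y)=0$, it is negligible for $V^{\red}$ and therefore for $W$. By
Proposition \ref{reduced}, $f(x')=0$. This holds for every $U$, so
$x'_{N}\in\overline{D_{N}}$.

Together with (\ref{closure}), this shows that the orbits $O_{N}x'_{N}$
and $D_{N}$ have the same closure. So they are equal for all $N$. By Lemma
\ref{limit}, $W\cong V^{\red}$.
\epf

The answer to the reconstruction problem follows immediately.

\begin{cor}\label{answer}
For self-dual algebras $V$ and $W$, the following are equivalent:
\begin{enumerate}
\item $V$ and $W$ have the same partition functions in all genera.
\item $V^{\red}$ and $W^{\red}$ are isomorphic.
\item $V$ and $W$ have a common degeneration.
\end{enumerate}
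Moreover, $V$ is reduced if and only if $V\cong V^{\red}$, and this holds
if and only if every degeneration of $V$ is isomorphic to $V$.
\end{cor}
\pf
By Theorem \ref{main}, 1 implies 2 and 2 implies 3. By Corollary
\ref{invariants}, 3 implies 1. Theorem \ref{main} also shows that $V$ is
reduced if and only if $V\cong V^{\red}$. In that case, $V$ is a
degeneration of each of its degenerations $W$. So the truncations of $V$
and $W$ have the same orbits, and $W\cong V$ by Lemma \ref{limit}. For the
converse, note that $V^{\red}$ is a degeneration of $V$.
\epf

By Remark \ref{omega}, two reduced vertex operator algebras with the same
partition functions are isomorphic as vertex operator algebras. In
particular, their central charges are equal.

\section{Automorphisms and two criteria for reconstruction}

In this section, we characterize reduced algebras by their symmetries and
give conditions under which no information is lost. For a self-dual
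algebra $V$ with point $x$, the group $\Aut(V)$ is the stabilizer of $x$ in
$O$. By Lemma \ref{limit}, its image $G_{N}$ in $O_{N}$ is a closed
subgroup. We need two more standard facts.

\begin{enumerate}
\item[(I3)] A reductive subgroup of $O_{N}$ is the full stabilizer of the
tensors that it fixes in the spaces $E_{\bn}$ with all $n_{i}\le N$
(see Proposition 3.1 in \cite{D}).
\item[(I4)] In the setting of (I1), for every $p\in X$ there is a
one-parameter subgroup $\lambda$ of $G$ such that
$\lim_{t\to0}\lambda(t)p$ exists and has a closed orbit (the
Hilbert--Mumford criterion, see \cite{B}).
\end{enumerate}

\begin{thm}\label{aut}
A self-dual algebra $V$ is reduced if and only if all the groups $G_{N}$
are reductive and $V^{\Aut(V)}=P(V)$.
\end{thm}
\pf
The condition is sufficient because the form is nondegenerate on the fixed
vectors of a reductive group.

Assume that $V$ is reduced and fix $N$. We keep the notation of the proof
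of Theorem \ref{main}. By Lemma \ref{limit}, there is $N'\ge N$ such that
the stabilizer of $x_{N'}$ has image $G_{N}$ in $O_{N}$. Since
$V\cong V^{\red}$, there are $M\ge N'$ and $p\in C_{M}$ such that
$\pi_{N'}(p)=x_{N'}$. Let $H$ be the image in $O_{N}$ of the stabilizer of
$p$. Then $H$ is reductive and $H\subset G_{N}$.

Let $\bn$ have all entries at most $N$, and let $T_{\bn}\subset E_{\bn}$
be the space of values of covariants at $x$. We have
$$T_{\bn}\subset E_{\bn}^{G_{N}}\subset E_{\bn}^{H}.$$
By (I2), the bilinear form $(f(p),h(p))$ on the covariants
$S_{M}\to E_{\bn}$ has rank $\dim E_{\bn}^{H}$. This form is equal to
$(f(x),h(x))$, whose rank is at most $\dim T_{\bn}$. So the three spaces
are equal. By (I3), $G_{N}=H$ is reductive. Taking $\bn=(n)$ and using
Corollary \ref{invariants}, we obtain $V^{\Aut(V)}=P(V)$.
\epf

The next result says that reconstruction can fail only if the reduced
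degeneration has continuous symmetries.

\begin{thm}\label{finite}
Let $V$ be a reduced self-dual algebra such that all the groups $G_{N}$ are
finite. Then every self-dual algebra $W$ with $Z^{W}=Z^{V}$ is isomorphic
to $V$.
\end{thm}
\pf
Fix $N$, and choose $M$ and $p$ as in the preceding proof. The stabilizer
of any point of $C_{M}$ is conjugate to that of $p$, so it has finite image
in $O_{N}$. Let $x'$ be a point of $W$. By (I4), there is a one-parameter
subgroup $\lambda$ of $O_{M}$ such that
$p'=\lim_{t\to0}\lambda(t)x'_{M}$ lies in $C_{M}$. The subgroup $\lambda$
is connected and fixes $p'$. So its image in $O_{N}$ is trivial, and
$$x'_{N}=\pi_{N}(p')\in O_{N}x_{N}.$$
This holds for all $N$. By Lemma \ref{limit}, $W\cong V$.
\epf

A {\it real form} of $V$ is a graded real subspace $V_{\R}$ that contains
$\one$, is closed under $L(1)$ and all products, and satisfies
$V=V_{\R}\oplus iV_{\R}$. By (\ref{form}), the bilinear form is real on
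$V_{\R}$.

\begin{thm}\label{real}
Let $V$ be a self-dual algebra generated by the spaces $V_{(n)}$ for $n$
in a subset $I$ of $\N$. Assume that $V$ has a real form such that the
bilinear form is definite on $V_{\R}\cap V_{(n)}$ for each $n\in I$. Then
$V$ is reduced. In particular, two algebras of this kind with the same
partition functions are isomorphic.
\end{thm}
\pf
Let all entries of $\bn$ belong to $I$. The values of networks are real
tensors, and the form is definite on the real tensors in $V_{\bn}$. So the
form is nondegenerate on the complex span of these values. Thus every
negligible covariant with values in $E_{\bn}$ vanishes at the point $x$ of
$V$.

Let $v$ be a homogeneous element of the radical of the form on $P(V)$.
Then $v=f(x)$ for a negligible covariant $f$. For $\bn$ as above and any
$\mm$ such that $\Phi_{\mm}$ maps $V_{\bn}$ into the weight space of $v$,
the covariant $\Phi_{\mm}^{t}f$ is negligible and hence vanishes at $x$.
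So $v$ is orthogonal to all the spaces $\Phi_{\mm}(V_{\bn})$. These spaces
span $V$, and therefore $v=0$.
\epf

For example, Theorem \ref{real} applies to every self-dual algebra with a
real form that is generated by a positive definite weight two subspace,
whatever the signature of the form in higher weights.

\section{Families with the same reduced degeneration}

In this section, we show that the set of algebras with a given reduced
degeneration can be arbitrarily large. We use the vertex algebras attached
to commutative associative algebras by Lam \cite{La}. Coincidences with
free field partition functions are known in physics for related
nonreductive symmetry algebras (see \cite{KK} and \cite{BGMO}).

Let $A$ be a finite-dimensional commutative associative algebra, not
necessarily unital, with a nondegenerate symmetric bilinear form satisfying
$\langle ab,d\rangle=\langle a,bd\rangle$. Consider the Lie algebra spanned
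by $a(m)$ for $a\in A$ and $m\in\Z$ and by a central element $\kappa$, with
$$[a(m),b(n)]=(m-n)(ab)(m+n)
+\frac{m^{3}-m}{12}\langle a,b\rangle\delta_{m+n,0}\kappa.$$
Let $V(A)$ be the module induced from the line $\C\one$ on which $\kappa$
acts as $1$ and $a(m)$ acts as $0$ for $m\ge-1$. It is a vertex algebra
freely generated by the fields $\sum_{m}a(m)x^{-m-2}$, and
$[L(j),a(m)]=(j-m)a(j+m)$ makes it a M\"obius vertex algebra of CFT type.
Since $V(A)_{(1)}=0$, it has an invariant form, and $a(m)$ is adjoint to
$a(-m)$. The space $V(A)_{(2)}$ is identified with $A$, and $a_{1}b=2ab$.
If $A$ has a unit $e$, then $e(-2)\one$ is a conformal vector of central
charge $\langle e,e\rangle$.

When $\dim A=r$ and the product of $A$ is zero, we denote $V(A)$ by
$\mathcal{F}_{r}$. This is the algebra of $r$ generalized free fields of
weight $2$. Take an orthonormal basis of $A$. The ordered monomials in its
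modes $a(-m)$, $m\ge2$, give an orthogonal basis of $\mathcal{F}_{r}$ with
positive norms. So $\mathcal{F}_{r}$ is self-dual, and it is reduced by
Theorem \ref{real}. It has no conformal vector, since every $a(0)$ acts on
it as $0$.

Let $U=\C^{s}$ and let $\Theta$ be a symmetric trilinear form on $U$.
Define
$$A_{\Theta}=\C e\oplus U\oplus U^{*}\oplus\C f.$$
Here $e$ is the unit, $uu'=\Theta(u,u',\cdot)\in U^{*}$ and
$u\xi=\xi u=\xi(u)f$ for $u,u'\in U$ and $\xi\in U^{*}$, and the remaining
products are $0$. This algebra is commutative and associative. For
$c\in\C$, let $\theta_{c}$ be the functional with $\theta_{c}(e)=c$ and
$\theta_{c}(f)=1$ that vanishes on $U\oplus U^{*}$. The form
$\langle a,b\rangle=\theta_{c}(ab)$ is nondegenerate. We denote the
resulting vertex operator algebra $V(A_{\Theta})$ by $V_{\Theta,c}$. Its
central charge is $c$.

We call $\Theta$ {\it concise} if $\Theta(u,\cdot,\cdot)\ne0$ for all
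$u\ne0$.

\begin{thm}\label{examples}
For all $\Theta$ and $c$, the vertex operator algebra $V_{\Theta,c}$ is
simple and self-dual, and
$$V_{\Theta,c}^{\red}\cong\mathcal{F}_{2s+2}.$$
In particular, its partition functions depend only on $s$. If $\Theta$ and
$\Theta'$ are concise and $V_{\Theta,c}\cong V_{\Theta',c'}$, then $c=c'$,
and $\Theta$ and $\Theta'$ are in the same $GL(U)$-orbit.
\end{thm}
\pf
Let $e'=e-\frac{c}{2}f$. Then
$\langle e',e'\rangle=\langle f,f\rangle=0$ and $\langle e',f\rangle=1$.
For $t\ne0$, let $g_{t}$ be the isometry of $A_{\Theta}$ that acts on
$\C e'$, $U$, $U^{*}$ and $\C f$ as $t^{3}$, $t$, $t^{-1}$ and $t^{-3}$,
respectively. Let $A^{t}$ be the same space with the same bilinear form and
with the product $a\circ_{t}b=g_{t}^{-1}((g_{t}a)(g_{t}b))$.

Up to the order of the arguments, the trilinear form $\langle ab,d\rangle$
can be nonzero only on triples of the types
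$$(e',e',e'),\qquad(e',e',f),\qquad(e',u,\xi),\qquad(u,u',u'').$$
On passing to $A^{t}$, the first of these components is multiplied by
$t^{9}$ and the others by $t^{3}$. So the product of $A^{t}$ is polynomial
in $t$, and it extends to the zero product at $t=0$. Thus
$V(A^{t})\cong V_{\Theta,c}$ for $t\ne0$, while
$V(A^{0})=\mathcal{F}_{2s+2}$.

Identify all the spaces $V(A^{t})$ by a fixed Poincar\'e--Birkhoff--Witt
basis. The matrix entries of the products and of $L(1)$ are polynomials in
$t$. By (\ref{form}), so are the entries of the Gram matrix in each weight.
Its determinant is nonzero at $t=0$ and hence at some $t\ne0$. Therefore
the form on $V_{\Theta,c}$ is nondegenerate in every weight, so that
$V_{\Theta,c}$ is self-dual and simple.

The tensor $\gamma_{n}$ is given by the inverse of the Gram matrix. So the
value of $\varepsilon$ on any Casimir word is a rational function of $t$
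that is regular at $0$. It is constant for $t\ne0$, and therefore takes the
same value at $0$. This proves that $V_{\Theta,c}$ and
$\mathcal{F}_{2s+2}$ have the same partition functions. Since the latter is
reduced, Theorem \ref{main} gives the first assertion.

An isomorphism $V_{\Theta,c}\to V_{\Theta',c'}$ preserves the conformal
vector by Remark \ref{omega}, so $c=c'$. In weight $2$, it gives an
isomorphism of algebras $A_{\Theta}\to A_{\Theta'}$. We may assume that
$s\ge1$. Let $\mathfrak{m}$ be the maximal ideal of $A_{\Theta}$. Since
$\Theta$ is concise, $\mathfrak{m}^{2}=U^{*}\oplus\C f$ and
$\mathfrak{m}^{3}=\C f$. The triple product on
$\mathfrak{m}/\mathfrak{m}^{2}\cong U$ is $\Theta f$. The same is true for
$\Theta'$. Hence $\Theta$ and $\Theta'$ are equivalent up to a nonzero
scalar, which can be absorbed into $GL(U)$.
\epf

\begin{rema}
{\rm The concise forms are a nonempty open subset of a space of dimension
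$\binom{s+2}{3}$, and the $GL(U)$-orbits have dimension at most $s^{2}$. So
for each $c$, Theorem \ref{examples} gives at least
$\binom{s+2}{3}-s^{2}$ moduli of freely and finitely generated simple
vertex operator algebras with the same partition functions. It also shows
that, without reducedness, the partition functions determine neither the
central charge nor the existence of a conformal vector. The continuous
symmetries required by Theorem \ref{finite} are given here by the action of
$O(2s+2,\C)$ on $\mathcal{F}_{2s+2}$.}
\end{rema}

\end{document}
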